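# Law of large numbers for wide deep neural networks with feature learning: the continuous-time limit and its rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a fully connected network with any fixed number of hidden layers of width $N$ and a bounded smooth activation. The network is in the maximal update parametrization and is trained by noisy mini-batch stochastic gradient descent with step $\eta$. Its infinite-width limit was known for a bounded number of steps. We prove that, for every positive noise level, the limit exists in continuous time on arbitrary horizons. It is the unique solution of a gradient equation on $L^2$ spaces, and training converges to it as $N\to\infty$ and $\eta\to0$, with no relation between $N$ and $\eta$. The error is at most $(N^{-1/2}+\eta^{1/2})^{1-o(1)}$, and the exponent of $N$ is optimal. Without noise, we obtain existence, uniqueness and convergence on a time interval independent of $N$ and $\eta$.

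**Keywords.** Deep neural networks, maximal update parametrization, law of large numbers, Langevin dynamics, cavity method.

**AMS classification (2020).** 68T07, 60K35, 60H10, 60B20.

## 1 Setting and main results

### 1.1 Introduction

**Setting and goal.** With one hidden layer, the neurons of a wide network form a mean-field particle system, and stochastic gradient descent (SGD) with small steps converges to a deterministic evolution equation [9, 12, 15]. For deeper networks, the corresponding scaling is the maximal update parametrization ($\mu$P) of Yang and Hu [19]. The hidden weight matrices then have entries of size $N^{-1/2}$. They are reused at every step together with their transposes, and their randomness does not average out.

The infinite-width limit under $\mu$P is known when the number of steps stays fixed. Chizat, Colombo, Fernández-Real and Figalli [8, Section 1] ask whether it has a well-posed continuous-time limit. They prove that it does for linear networks and list the nonlinear case as unresolved. We answer this question for nonlinear networks of any depth: for all times when the training is noisy, and for short times when it is not.

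Fix $d\ge1$ and a number $L\ge2$ of hidden layers. The weights are $\theta=(U,W^2,\dots,W^L,v)$, with $U\in\mathbf R^{N\times d}$, $W^l\in\mathbf R^{N\times N}$ and $v\in\mathbf R^N$. We equip $\mathbf R^N$ with $\langle g,g'\rangle=N^{-1}\sum_ig_ig'_i$ and write $g\otimes g'$ for the map $e\mapsto g\langle g',e\rangle$. Functions and products of vectors act coordinatewise. For an input $x$, the forward and backward passes are

$$h^1=Ux,\qquad a^l=\phi(h^l),\qquad h^{l+1}=W^{l+1}a^l,\qquad f(\theta,x)=\langle v,a^L\rangle,\tag{1.1}$$

$$z^L=v,\qquad \delta^l=\phi'(h^l)\,z^l,\qquad z^{l-1}=(W^l)^*\delta^l.\tag{1.2}$$

We call $h^l,a^l,z^l,\delta^l$ the *fields* of layer $l$. For the square loss and the $\mu$P learning rates, the descent direction at a data point $(x,y)$ is

$$b(\theta;x,y)=(y-f(\theta,x))\,\big(\delta^1x^{\mathsf T},\ (\delta^l\otimes a^{l-1})_{2\le l\le L},\ a^L\big).\tag{1.3}$$

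Given a step $\eta\in(0,1]$, a weight decay $\lambda\ge0$, a noise level $\sigma\ge0$ and mini-batches $B_k$, the algorithm is

$$\theta_{k+1}=e^{-\lambda\eta}\theta_k+\frac{\eta}{|B_k|}\sum_{(x,y)\in B_k}b(\theta_k;x,y)+\sigma s_\eta\,\varepsilon_k,\qquad s_\eta^2=\int_0^\eta e^{-2\lambda s}\,\mathrm ds,\tag{1.4}$$

where the $\varepsilon_k$ are Gaussian. For $\lambda=0$ and $\eta$ of order $1/N$, this is the deep version of the algorithm of Descours, Guillin, Michel and Nectoux [9]. A fixed $\sigma>0$ corresponds to their noise exponent $\beta=1/2$, and $\beta>1/2$ gives $\sigma\to0$.

**Related works.** The limit of a fixed number of steps follows from the theory of tensor programs [18, 19], and it is written with limiting operators in [20]. Recent work refines this picture:

- Rates for Gaussian-process limits of tensor programs are given in [1].
- A central limit theorem for a fixed number of training steps is proved in [17].
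- Quantitative limits for residual networks, again after a bounded number of steps, are proved in [7].

These results do not give the limit of $T/\eta\to\infty$ steps. For instance, the constants in [7] grow super-exponentially with the number of steps.

In continuous time, Bordelon and Pehlevan [5] describe the limit by a non-rigorous path integral calculation. Rigorous results cover deep linear networks [8], flows driven by a random data matrix with Lipschitz nonlinearities [6], and multilayer networks with hidden weights of size $1/N$ [2, 14]. In the last scaling, the random matrix effects disappear. To our knowledge, no continuous-time limit has been proved for (1.1)–(1.4) with a nonlinear activation, even for $L=2$ and short times.

### 1.2 Main results

#### 1.2.1 Notation and assumptions

**Assumptions.** The following hold throughout.

- **A1.** The function $\phi$ is of class $\mathcal C^3$, and $\phi,\phi',\phi'',\phi'''$ are bounded.
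- **A2.** The data law $\pi$ is a probability measure on $\mathcal X\times[-1,1]$, where $\mathcal X$ is the closed unit ball of $\mathbf R^d$. The mini-batches have arbitrary deterministic sizes, and all their elements are independent with law $\pi$.
- **A3.** The variables $\theta_0,\varepsilon_0,\varepsilon_1,\dots$ are i.i.d. and independent of the mini-batches. Their entries are independent centered Gaussian variables, of variance $1$ in $U$ and $v$, and of variance $1/N$ in $W^l$.

**Networks on $L^2$ spaces.** Let $H_l=L^2(\Omega_l)$, $1\le l\le L$, where the $\Omega_l$ are probability spaces. Width $N$ is the case of the uniform measure on $\{1,\dots,N\}$. Formulas (1.1)–(1.3) make sense for $U\in H_1^d$, bounded operators $W^l:H_{l-1}\to H_l$, and $v\in H_L$. We use two norms:

$$|\theta|_*=\max\big(\|U\|,\max_l\|W^l\|_{\rm op},\|v\|\big),\qquad \|\theta\|^2=\|U\|^2+\sum_l\|W^l\|_{\rm HS}^2+\|v\|^2.$$

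The second norm dominates the first and defines a Hilbert space $\mathcal H$. At width $N$, $\|\cdot\|_{\rm HS}$ is the Frobenius norm. The drift $b(\theta)=\int b(\theta;x,y)\,\mathrm d\pi$ belongs to $\mathcal H$. It is minus the gradient along $\mathcal H$ of the risk $\frac12\int(y-f)^2\mathrm d\pi$.

An *environment* is a path $t\mapsto G_t$ of parameters that is continuous for $|\cdot|_*$. The training equation in the environment $G$ is

$$\theta_t=G_t+u_t,\qquad u_t=\int_0^te^{-\lambda(t-s)}\,b(\theta_s)\,\mathrm ds,\qquad u\in\mathcal C([0,T],\mathcal H).\tag{1.5}$$

At width $N$, the environment $G^N$ carries the initialization and the noise:

$$G_0^N=\theta_0,\qquad \mathrm dG^N_t=-\lambda G^N_t\,\mathrm dt+\sigma\,\mathrm d\mathsf B_t.$$

Here $\mathsf B$ is an independent Brownian motion such that $\mathsf B_1$ has the law of $\theta_0$. We realize the noise of (1.4) as $\sigma s_\eta\varepsilon_k=G^N_{(k+1)\eta}-e^{-\lambda\eta}G^N_{k\eta}$ and set $\theta^{N,\eta}_t=\theta_{\lfloor t/\eta\rfloor}$. For $\eta=0$, $\theta^{N,0}$ denotes the solution of (1.5) in $G^N$. It is the Langevin dynamics if $\sigma>0$ and the gradient flow if $\sigma=0$.

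**The limit environment.** The next statement reformulates the master theorem for tensor programs. It is proved in Appendix B.

**Proposition 1.** *There are probability spaces $\Omega_l$ and an environment $\bar G$ on them, depending only on $L,d,\lambda,\sigma$, with the following property. Compute finitely many vectors from $G^N$ by a fixed sequence of operations of these types:*

1. *take a column of the $U$-component, or the $v$-component, of some $G^N_t$;*
2. *apply a matrix component of some $G^N_t$, or its transpose;*
3. *apply a continuous function of at most linear growth to vectors of one layer;*
4. *multiply a vector by the scalar product of two vectors of one layer.*

*Then the joint empirical law of the vectors of each layer converges, in probability and in the Wasserstein distance $\mathsf W_2$, to the joint law of the elements computed in the same way from $\bar G$.*

**Observables.** Let $X^l(\theta,x)=(h^l,a^l,z^l,\delta^l)$. Fix a layer $l$, an integer $m$, and $\Psi\in\mathcal C^2(\mathbf R^{4m})$ with bounded Hessian. For a trajectory $\theta$ and $(\mathbf t,\mathbf x)\in[0,T]^m\times\mathcal X^m$, set

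$$F(\theta;\mathbf t,\mathbf x)=\int_{\Omega_l}\Psi\big(X^l(\theta_{t_1},x_1),\dots,X^l(\theta_{t_m},x_m)\big).$$

Examples are the output $f(\theta_t,x)$, the feature kernels $\langle a^l(\theta_t,x),a^l(\theta_s,x')\rangle$, and the corresponding kernels of the $\delta^l$.

#### 1.2.2 Law of large numbers

**Theorem 1.** *Let $\sigma>0$ and $T>0$.*

1. *Equation (1.5) in the environment $\bar G$ has a unique solution $\bar\theta$ on $[0,T]$. For some $c>0$,*
$$\sup_{t\le T,\ x\in\mathcal X,\ l}\ \int_{\Omega_l}\exp\big(c\,|z^l(\bar\theta_t,x)|^2\big)<\infty.$$
2. *For every observable $F$,*
$$\mathcal E_{N,\eta}:=\sup_{\mathbf t,\mathbf x}\big|F(\theta^{N,\eta};\mathbf t,\mathbf x)-F(\bar\theta;\mathbf t,\mathbf x)\big|\longrightarrow0$$
*in probability, as $N\to\infty$ and $\eta\to0$ in any manner. The value $\eta=0$ is allowed.*

**On the proof of Theorem 1.** Our argument resembles that of [9] in outline. There, SGD is written as a pre-limit equation, made of a drift, a martingale and remainders. The error is split in two by an auxiliary system built on the same initial weights. The distance to that system is then bounded by a Gronwall argument in a Hilbert norm. In [9], the obstacle to closing this argument is the loss of one derivative, which their Lemma B.2 removes.

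Here the obstacle is a loss of integrability. The product $\phi'(h)z$ is not locally Lipschitz on $L^2\times L^2$, and the natural estimates bound $z$ only in $L^2$. Our auxiliary system clips $z$ at a level $M$. Gronwall's lemma then costs $e^{CM}$, whatever the depth. The main step, Proposition 2.4, shows that clipping creates an error of only $e^{-cM^2}$, uniformly in $N$. To prove it, we disconnect one neuron and show that Girsanov's theorem reconnects it at a cost independent of $N$.

Several ingredients are borrowed. Removing one unit is the cavity method [13], implemented rigorously in [7]. Girsanov's theorem was applied to disordered Langevin dynamics in [3]. Balancing a truncation against Gaussian tails appears in [4, 14], and passing from discrete to continuous time in a random matrix limit appears in [6].

#### 1.2.3 Rate of convergence and the noiseless case

**Theorem 2.** *Let $\sigma>0$, $T>0$, and let $F$ be an observable. There is $C>0$, independent of $\pi$ and of the batch sizes, such that whenever $\rho:=N^{-1/2}+\eta^{1/2}\le1/2$,*

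$$\mathbf E\big[1\wedge\mathcal E_{N,\eta}\big]\le C\rho\,\exp\big(C\sqrt{\log(1/\rho)}\big).$$

**Remark 1.** The exponent of $N$ is optimal. Given the hidden layers, $f(\theta_0,x)$ is a centered Gaussian variable of variance $\|a^L\|^2/N$. For $\phi=\tanh$ and $x\ne0$, the norm $\|a^L\|$ has a positive limit.

To prove Theorem 2, we interpolate between one network of width $2n$ and two networks of width $n$. The idea of such an interpolation is due to Guerra and Toninelli [10], for spin glasses.

**Theorem 3.** *There is $T_0>0$, depending only on $L,d,\lambda,\phi$, such that both conclusions of Theorem 1 hold for $\sigma=0$ and $T=T_0$. The same limit is obtained if (1.4) is run with a noise level $\sigma_N\to0$.*

**Remark 2.** Our constants in Theorems 1 and 2 degenerate as $\sigma\to0$, and we do not prove that the noiseless limit extends beyond $T_0$. Unbounded or nonsmooth activations, and the behavior as $t\to\infty$, are not treated.

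## 2 Proof of Theorem 1

The constants $C,c>0$ may depend on $T,L,d,\lambda,\sigma,\phi,m,\Psi$ and on nothing else. For $M\ge1$, $\Lambda$ denotes a constant of the form $e^{CM}$. All of them may change from line to line.

By Lemma A.1, there is $R_0$ such that $\mathcal A_N=\{\sup_{t\le T}|G^N_t|_*\le R_0\}$ has probability at least $1-e^{-N}$. The same lemma shows that the modulus of continuity $\omega_N$ of $G^N$ on $[0,T]$ satisfies

$$\mathbf E[\omega_N(\eta)]\le C\sqrt{\eta\log(2/\eta)}.\tag{2.1}$$

By Appendix B, $\bar G$ is bounded by $R_0$ and is $\frac12$-Hölder on $[0,T]$. In Section 2.1, the spaces are arbitrary and the environments are bounded by $2R_0+2$.

### 2.1 Auxiliary system and pre-limit equation

#### 2.1.1 The clipped system

Fix a smooth odd function $\kappa$ with bounded second derivative such that $\kappa(z)=z$ on $[-1,1]$, $0\le\kappa'\le1$ and $|\kappa|\le2$. Set $\kappa_M(z)=M\kappa(z/M)$ and $\kappa_\infty(z)=z$. Replace the middle relation of (1.2) by

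$$\delta^l=\phi'(h^l)\,\kappa_M(z^l).$$

We write $X_M$ for the resulting fields of all layers, $z_M^l$ for the $z$-fields among them, and $b_M,F_M$ for the resulting drift and observables. The *clipped equation* is (1.5) with $b_M$ in place of $b$.

We also consider recursions of the form

$$\theta'_k=G'_k+u'_k,\qquad u'_0=0,\qquad u'_{k+1}=e^{-\lambda\eta}u'_k+\eta\int b_{M'}(\theta'_k;x,y)\,\mathrm d\pi_k,\tag{2.2}$$

where $|G'_k|_*\le2R_0+2$ and the $\pi_k$ are probability measures on $\mathcal X\times[-1,1]$. Algorithm (1.4) is the case where $M'=\infty$, $G'_k=G^N_{k\eta}$, and $\pi_k$ is the empirical measure of $B_k$.

**Lemma 2.1.** *For any clipping level in $[1,\infty]$, solutions of the clipped equation and of (2.2) satisfy $\|u\|\le C$ up to time $T$. The $v$-component of $u$ is bounded pointwise by $C$.*

*Proof.* Since $\phi$ is bounded, the $v$-component of the drift is bounded pointwise by $C(1+\|v\|)$. Gronwall's lemma bounds $\|v\|$, and hence $|f|$ and $\|\delta^L\|$. If $\|\delta^l\|$ is bounded, so is the Hilbert–Schmidt norm of the $W^l$-component of the drift. This bounds $\|W^l\|_{\rm op}$, and then $\|\delta^{l-1}\|$. A downward induction on $l$, ending with $U$, concludes the proof. ∎

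Fix $R$ such that $|\theta|_*<R$ along all these trajectories, and set

$$\tau_M(\theta,x)=\sum_l\big\|(|z^l_M(\theta,x)|-M)_+\big\|.$$

**Lemma 2.2.** *Let $1\le M<\infty$, $M\le M'\le\infty$, and $|\theta|_*,|\theta'|_*\le R$. With $D=|\theta-\theta'|_*+|x-x'|+|y-y'|$,*

$$\|X_{M'}(\theta',x')-X_M(\theta,x)\|+\|b_{M'}(\theta';x',y')-b_M(\theta;x,y)\|\le CMD+C\tau_M(\theta,x)\mathbf 1_{M'\ne M}.$$

*The same holds on any other ball, with another constant.*

*Proof.* All fields are bounded in $L^2$, and the forward fields differ by at most $CD$. Mark the fields of $(\theta',x',M')$ with a tilde. In each layer,

$$\tilde\delta-\delta=\phi'(\tilde h)[\kappa_{M'}(\tilde z)-\kappa_{M'}(z)]+\phi'(\tilde h)[\kappa_{M'}(z)-\kappa_M(z)]+[\phi'(\tilde h)-\phi'(h)]\kappa_M(z).$$

We have $|\kappa_{M'}(z)-\kappa_M(z)|\le(|z|-M)_+$ and $|\kappa_M|\le2M$. Therefore

$$\|\tilde\delta^l-\delta^l\|\le C\|\tilde z^l-z^l\|+C\tau_M\mathbf 1_{M'\ne M}+CMD,\qquad\|\tilde z^{l-1}-z^{l-1}\|\le R\|\tilde\delta^l-\delta^l\|+CD.$$

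The factor $M$ occurs only in a source term, so the downward induction gives a bound linear in $M$. The bound on the drift follows from (1.3). ∎

By Lemmas 2.1 and 2.2 and the Cauchy–Lipschitz theorem, the clipped equation has a unique solution $\theta^M=G+u^M$ for $M<\infty$. We denote it by $\theta^{N,M}$ in $G^N$ and by $\bar\theta^M$ in $\bar G$. A superscript $M$ always refers to the clipping level. At finite width, the drift is locally Lipschitz for $M=\infty$ too, so $\theta^{N,0}$ is well defined. Lemma 2.2 also gives

$$\|X_M(\theta^M_t,x)-X_M(\theta^M_s,x')\|\le CM\big(|G_t-G_s|_*+|t-s|+|x-x'|\big).\tag{2.3}$$

We set $\tau^*_M(\theta^M)=\sup_{t\le T,\,x\in\mathcal X}\tau_M(\theta^M_t,x)$.

#### 2.1.2 Pre-limit equation and remainder terms

Iterating (2.2) gives the pre-limit equation

$$u'_k=\eta\sum_{j<k}e^{-\lambda\eta(k-1-j)}b_{M'}(\theta'_j)+\mathcal M_k,\tag{2.4}$$

where

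$$\mathcal M_k=\eta\sum_{j<k}e^{-\lambda\eta(k-1-j)}\int b_{M'}(\theta'_j;x,y)\,\mathrm d(\pi_j-\pi).$$

Let $\mathcal M^*=\max_{k\eta\le T}\|\mathcal M_k\|$ and $\omega=\sup_{t\le T}|G'_{\lfloor t/\eta\rfloor}-G_t|_*$.

**Proposition 2.3.** *Let $1\le M<\infty$ and $M\le M'\le\infty$. For all $t\le T$ and $x\in\mathcal X$, with $k=\lfloor t/\eta\rfloor$,*

$$\|u'_k-u^M_t\|+\|X_{M'}(\theta'_k,x)-X_M(\theta^M_t,x)\|\le\Lambda\big(\eta+\omega+\mathcal M^*+\tau^*_M(\theta^M)\mathbf 1_{M'\ne M}\big).$$

*If $\theta'$ is instead a solution of the equation with level $M'$ in the same environment $G$, this holds at time $t$ with $\eta=\omega=\mathcal M^*=0$.*

*Proof.* By Lemma 2.2, $u^M_{k\eta}$ differs from $\eta\sum_{j<k}e^{-\lambda\eta(k-1-j)}b_M(\theta^M_{j\eta})$ by at most $CM(\eta+\omega)$. Subtract this sum from (2.4) and apply Lemma 2.2 again. The error $e_k=\|u'_k-u^M_{k\eta}\|$ satisfies

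$$e_k\le CM\eta\sum_{j<k}e_j+CM(\eta+\omega)+\mathcal M^*+C\tau_M^*(\theta^M)\mathbf 1_{M'\ne M}.$$

Gronwall's lemma bounds $e_k$, and Lemma 2.2 then bounds the fields. In continuous time the sums become integrals. ∎

We use two bounds on $\mathcal M^*$.

*The algorithm.* Condition on $G^N$, on the event $\mathcal A_N$. Then $e^{\lambda\eta k}\mathcal M_k$ is an $\mathcal H$-valued martingale with increments bounded by $C\eta$. By Doob's inequality,

$$\mathbf E[\mathbf 1_{\mathcal A_N}\mathcal M^*]\le C\sqrt\eta.\tag{2.5}$$

*Schemes.* A *scheme* is the recursion (2.2) with $M'=M<\infty$, a step $\gamma\in(0,1]$, $G'_k=G_{k\gamma}$, and all $\pi_k$ equal to one finitely supported measure $\pi'$. By Lemma 2.2, a scheme satisfies

$$\mathcal M^*\le CM\,\mathsf W_1(\pi,\pi').\tag{2.6}$$

### 2.2 Gaussian tails of the backward fields

**Proposition 2.4.** *Let $\sigma>0$. For all $N$, $M\in[1,\infty)$, $t\le T$, $x\in\mathcal X$, $l\le L$ and $i\le N$,*

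$$\mathbf E\Big[\mathbf 1_{\mathcal A_N}\exp\big(c\,|z^l_M(\theta^{N,M}_t,x)_i|^2\big)\Big]\le C.$$

*Proof.* For $l=L$, Lemma 2.1 shows that $z^L_i=v_i$ is a Gaussian variable plus a bounded term. Fix $l<L$ and $i$.

In this proof, $|\cdot|_p$ is the unnormalized $\ell^p$ norm and a dot is the unnormalized scalar product. Let $\mathsf w$ be the $i$-th column of $W^{l+1}$, and let $\Pi$ be the projection that sets $\mathsf w$ to zero. Write $\theta^\circ=\Pi\theta$, and mark its fields with a circle. If $|\theta|_*\le R$, then $|\theta^\circ|_*\le R$ and $|\mathsf w|_2\le R$.

**Step 1. The effect of one column.** Define

$$g^{l+1}=\mathsf w,\qquad g^{j+1}=W^{j+1}\big(\phi'(h^{\circ j})g^j\big)\quad(l<j<L),$$

$$Y(\theta,x)=1+|\mathsf w\cdot\delta^{\circ\,l+1}|+\sum_{j>l}\Big(|g^jz^{\circ j}|_2+\sqrt N\,|g^j|_4^2\Big).$$

We claim that for $|\theta|_*\le R$,

$$|z^l_i|+\sqrt N\,\big\|b_M(\theta;x,y)-\Pi b_M(\theta^\circ;x,y)\big\|\le CY(\theta,x).\tag{2.7}$$

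For $j\le l$ we have $h^j=h^{\circ j}$. For $j>l$ we have $|h^j-h^{\circ j}|_2\le C$, and we write $h^j-h^{\circ j}=a^l_ig^j+e^j$. Then $e^{l+1}=0$, and Taylor's formula gives

$$|e^{j+1}|_2\le C\big(|e^j|_2+|g^j|_4^2\big).$$

Thus $\sqrt N|e^j|_2\le CY$. Since $|z^{\circ j}|_\infty\le|z^{\circ j}|_2\le C\sqrt N$ and $|\kappa_M(z)|\le|z|$, we obtain for $j>l$

$$|\delta^j-\delta^{\circ j}|_2\le C\big(|z^j-z^{\circ j}|_2+|g^jz^{\circ j}|_2+|z^{\circ j}|_\infty|e^j|_2\big)\le C|z^j-z^{\circ j}|_2+CY.$$

Starting from $z^L=z^{\circ L}$, induction gives $|\delta^j-\delta^{\circ j}|_2\le CY$ for $j>l$. If $\mathsf e_i$ is the $i$-th basis vector,

$$z^l-z^{\circ l}=(W^{l+1})^*(\delta^{l+1}-\delta^{\circ\,l+1})+(\mathsf w\cdot\delta^{\circ\,l+1})\,\mathsf e_i.$$

Hence $|z^l-z^{\circ l}|_2\le CY$. This bounds $z^l_i$, because $z^{\circ l}_i=0$. In the layers $j\le l$ the forward fields agree, so the bound propagates downward.

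All fields of $\theta$ and $\theta^\circ$ therefore differ by at most $CY/\sqrt N$ in the normalized norm, and so do the drifts. Finally, the column that $\Pi$ removes from $b_M(\theta^\circ;x,y)$ is $(y-f^\circ)a^l_i\delta^{\circ\,l+1}/N$, of Euclidean norm at most $C/\sqrt N$. This proves (2.7).

**Step 2. The case of an independent column.** Fix $\theta^\circ$ with $|\theta^\circ|_*\le R$. Let $\mathsf w=\varsigma N^{-1/2}\xi$, where $\xi$ is a standard Gaussian vector and $0\le\varsigma\le C$. We claim that

$$\mathbf E\big[\mathbf 1_{|\mathsf w|_2\le R}\,e^{cY^2}\big]\le C.\tag{2.8}$$

Each $g^j$ is the image of $\mathsf w$ under a fixed matrix of norm at most $C$. Its coordinates are thus centered Gaussian variables of variance at most $C/N$. It follows that $|\mathsf w\cdot\delta^{\circ\,l+1}|$ and $|g^jz^{\circ j}|_2$ have means at most $C$. Both are $C$-Lipschitz functions of $\xi$, so they have Gaussian tails.

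The function $\sqrt N|g^j|_4$ is also $C$-Lipschitz in $\xi$, and $\mathbf E|g^j|_4\le CN^{-1/4}$. Hence $Z=\sqrt N(|g^j|_4-\mathbf E|g^j|_4)_+$ has Gaussian tails. When $|\mathsf w|_2\le R$, we have $Z/\sqrt N\le|g^j|_2\le C$, and so

$$\sqrt N|g^j|_4^2\le C+2Z^2/\sqrt N\le C+CZ.$$

This proves (2.8).

**Step 3. Change of measure.** Let $P$ be the law of $\theta^{N,M}$, which is a diffusion with drift $b_M(\theta)-\lambda\theta$. Let $Q$ be the law of the diffusion with the same initial law and noise, and with drift $\Pi b_M(\Pi\theta)-\lambda\theta$. The proof of Lemma 2.1 shows that the latter does not explode.

Under $Q$, the process $\theta^\circ$ is autonomous, and $\mathsf w$ is an Ornstein–Uhlenbeck process independent of it. Let $\mathsf T$ be the first time at which $|\theta_t|_*\ge R$. By (2.8),

$$\mathbf E_Q\big[\exp\big(c\,Y(\theta_t,x)^2\mathbf 1_{t<\mathsf T}\big)\big]\le C\qquad(t\le T,\ x\in\mathcal X).\tag{2.9}$$

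In the coordinates $(U,\sqrt NW^l,v)$, the noise is $\sigma$ times a standard Brownian motion, and the Euclidean norm is $\sqrt N\|\cdot\|$. We therefore set

$$A_t=\frac N{\sigma^2}\int_0^{t\wedge\mathsf T}\|b_M(\theta_s)-\Pi b_M(\Pi\theta_s)\|^2\,\mathrm ds.$$

Apply (2.7), (2.9) and Jensen's inequality in time and in the data. There is $c_1>0$ such that

$$\mathbf E_Q\Big[\exp\Big(c_1\frac{A_t-A_s}{t-s}\Big)\Big]\le C\qquad(0\le s<t\le T).\tag{2.10}$$

For $K>0$, let $\mathsf T_K=T\wedge\mathsf T\wedge\inf\{t:A_t\ge K\}$. Girsanov's theorem applies up to $\mathsf T_K$, and the density of $P$ with respect to $Q$ has second moment at most $e^K$. For every event $\mathcal B$ determined by the path up to $\mathsf T_K$, this gives

$$P(\mathcal B)\le e^{K/2}\,Q(\mathcal B)^{1/2}.\tag{2.11}$$

**Step 4. Arbitrary horizons.** We divide time into short intervals, as in Beneš' criterion [11, Section 3.5]. Choose an integer $n_0$ with $T/n_0\le c_1/4$, and let $t_j=jT/n_0$. If $A_T\ge2^{n_0}K$, then one of the events

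$$\mathcal B_j=\{A_{t_j}<2^jK,\ A_{t_{j+1}}\ge2^{j+1}K\},\qquad0\le j<n_0,$$

occurs. By (2.10), $Q(\mathcal B_j)\le Ce^{-4\cdot2^jK}$. The event $\mathcal B_j$ is determined by the path up to $\mathsf T_{2^{j+1}K}$, so (2.11) gives $P(\mathcal B_j)\le Ce^{-2^jK}$. Consequently, $P(A_T\ge K)\le Ce^{-cK}$ for all $K>0$.

On $\{t<\mathsf T,\ A_t<K\}$ we have $t\le\mathsf T_K$. Thus (2.9) and (2.11) give

$$P\big(Y(\theta_t,x)>r,\ t<\mathsf T\big)\le Ce^{-cK}+Ce^{K/2-cr^2}.$$

Taking $K$ to be a small multiple of $r^2$ bounds the right-hand side by $Ce^{-cr^2}$. On $\mathcal A_N$ we have $\mathsf T>T$, and (2.7) concludes the proof. ∎

**Corollary 2.5.** *If $\sigma>0$, then $\mathbf E[\mathbf 1_{\mathcal A_N}\tau^*_M(\theta^{N,M})]\le Ce^{-cM^2}$ for all $N$ and $M\in[1,\infty)$.*

*Proof.* By Proposition 2.4, $\mathbf E[\mathbf 1_{\mathcal A_N}\tau_M(\theta^{N,M}_t,x)]\le Ce^{-c_2M^2}$ for each $(t,x)$. Use a grid of mesh $\nu$ in $[0,T]\times\mathcal X$, together with (2.1) and (2.3). The expectation of the supremum is at most

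$$C\nu^{-d-1}e^{-c_2M^2}+CM\sqrt{\nu\log(2/\nu)}.$$

Take $\nu=e^{-c_2M^2/(d+2)}$. ∎

### 2.3 Convergence of the auxiliary system

We first write a scheme in terms of its fields. A *pass* $p$ is one evaluation of all fields, at a step $k_p$ and an input $x_p$.

- The *training passes* are indexed by a step $k<\lfloor T/\gamma\rfloor$ and an atom $(x,y)$ of $\pi'$. Their weights are $w_p=\gamma\pi'(\{(x,y)\})$, with sum at most $T$.
- An observable adds $m$ *test passes*, to which we give the weight $1$.

Write $q\prec p$ if $q$ is a training pass with $k_q<k_p$. Set

$$r_q=y_q-\langle z^L_q,a^L_q\rangle,\qquad w_{pq}=w_qe^{-\lambda\gamma(k_p-1-k_q)},\qquad G_{k_p\gamma}=(G^U_p,(G^l_p)_l,G^v_p).$$

Eliminating $u'_k$ from the scheme gives

$$\begin{aligned}
h^1_p&=G^U_px_p+\sum_{q\prec p}w_{pq}r_q\,(x_q\cdot x_p)\,\delta^1_q,&
h^l_p&=G^l_pa^{l-1}_p+\sum_{q\prec p}w_{pq}r_q\langle a^{l-1}_q,a^{l-1}_p\rangle\delta^l_q,\\
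z^L_p&=G^v_p+\sum_{q\prec p}w_{pq}r_q\,a^L_q,&
z^{l-1}_p&=(G^l_p)^*\delta^l_p+\sum_{q\prec p}w_{pq}r_q\langle\delta^l_q,\delta^l_p\rangle a^{l-1}_q.
\end{aligned}\tag{2.12}$$

**Lemma 2.6.** *Let $\sigma\ge0$ and $M<\infty$. As $N\to\infty$, in probability,*

$$\mathcal D_{N,M}:=\sup_{\mathbf t,\mathbf x}\big|F_M(\theta^{N,M};\mathbf t,\mathbf x)-F_M(\bar\theta^M;\mathbf t,\mathbf x)\big|\to0,\qquad\tau^*_M(\theta^{N,M})\to\tau^*_M(\bar\theta^M).$$

*Proof.* System (2.12) uses only the operations of Proposition 1. At fixed times and inputs, the quantities $F_M$ and $\tau_M$ of a scheme in $G^N$ therefore converge to those of the same scheme in $\bar G$.

These quantities are Lipschitz functions of the fields on bounded subsets of $L^2$. By Proposition 2.3 and (2.6), on $\mathcal A_N$ they differ from those of $\theta^{N,M}$ by at most

$$\Lambda\big(\gamma+\omega_N(\gamma)+\mathsf W_1(\pi,\pi')\big).\tag{2.13}$$

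The same holds in $\bar G$, with $C\sqrt\gamma$ in place of $\omega_N(\gamma)$. Let $\gamma\to0$ and $\pi'\to\pi$, and use (2.1). This proves convergence at fixed times and inputs. Uniformity follows from (2.1) and (2.3). ∎

### 2.4 Existence, uniqueness, and end of the proof of Theorem 1

Corollary 2.5 and Lemma 2.6 give

$$\tau^*_M(\bar\theta^M)\le Ce^{-cM^2}\qquad(1\le M<\infty).\tag{2.14}$$

The rest of this section uses (2.14) and makes no other use of $\sigma>0$.

*Existence.* By Proposition 2.3, for $M\le M'<\infty$,

$$\sup_{t\le T}\|\bar u^{M'}_t-\bar u^M_t\|\le\Lambda\,\tau^*_M(\bar\theta^M)\le Ce^{-cM^2}.$$

Thus $\bar u^M$ converges in $\mathcal C([0,T],\mathcal H)$ to some $\bar u$. Set $\bar\theta=\bar G+\bar u$. Lemma 2.2 with $M'=\infty$ gives

$$\sup_{t,x}\Big(\|b(\bar\theta_t)-b_M(\bar\theta^M_t)\|+\|X_\infty(\bar\theta_t,x)-X_M(\bar\theta^M_t,x)\|\Big)\le Ce^{-cM^2}.\tag{2.15}$$

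Hence $\bar\theta$ solves (1.5). By (2.14) and (2.15), $\|(|z^l(\bar\theta_t,x)|-M)_+\|\le Ce^{-cM^2}$ for every $M\ge1$. This gives the stated Gaussian integrability.

*Uniqueness.* By Proposition 2.3 with $M'=\infty$, every solution of (1.5) in $\bar G$ is within $Ce^{-cM^2}$ of $\bar\theta^M$, for every $M$. It therefore equals $\bar\theta$.

*Convergence.* On $\mathcal A_N$, Proposition 2.3 and (2.15) yield

$$\mathcal E_{N,\eta}\le\Lambda\big(\eta+\omega_N(\eta)+\mathcal M^*+\tau^*_M(\theta^{N,M})\big)+\mathcal D_{N,M}+Ce^{-cM^2}.\tag{2.16}$$

Fix $M$, and let $N\to\infty$ and $\eta\to0$. By (2.1), (2.5), Lemma 2.6 and (2.14), the right-hand side converges in probability to a constant at most $Ce^{-cM^2}$. Since $M$ is arbitrary, Theorem 1 follows. ∎

## 3 Proof of Theorem 2

Fix $M<\infty$, a scheme $(\gamma,\pi')$, and a point $(\mathbf t,\mathbf x)$. In this section, $G$ denotes the finite family $(G^N_{k\gamma})_{k\gamma\le T}$, with the norm $|G|=\max_k|G^N_{k\gamma}|_*$. We write $F(G)$ for the observable of the scheme and $\bar F$ for its value in $\bar G$. By A1, $F$ is a $\mathcal C^2$ function of $G$.

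**Proposition 3.1.** *For all $N\ge1$ and $r\ge0$,*

$$\mathbf P\Big(\mathcal A_N\cap\big\{|F(G)-\bar F|>\Lambda(1+r)N^{-1/2}\big\}\Big)\le2e^{-r^2}.$$

The point is that $\Lambda=e^{CM}$ depends neither on the number of steps nor on the number of atoms of $\pi'$.

### 3.1 Derivatives of a scheme

Assume $|G|\le2R_0+2$. We call *nodes* the passes, together with one last node of weight $1$ that evaluates $F$ from the test fields. Each node performs a bounded number of operations, of two kinds.

- **Kind I.** These are affine maps, the bounded bilinear maps in (1.1)–(1.3), and the final map $X\mapsto\int\Psi(X)$. Their first and second derivatives have norm at most $C$.
- **Kind II.** These are the coordinatewise maps $\phi(h)$ and $\phi'(h)\kappa_M(z)$. Their first and second partial derivatives are bounded pointwise by $CM$.

For nodes $p,q$, let $c_{pq}=w_p+\mathbf 1_{p=q}$. Since $\sum_pw_p\le C$,

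$$\sum_pc_{pq}\le C,\qquad\sum_qc_{pq}c_{qp'}\le Cc_{pp'}.\tag{3.1}$$

Let $o$ be an operation of node $p$, and let $V$ be a quantity used or computed at node $q$. Denote by $J_{o\to V}$ the derivative of $V$ with respect to an additive perturbation of the output of $o$. Such a perturbation changes the quantities of node $p$ by a factor at most $(CM)^C$. It reaches other nodes only through the next iterate or the last node, and it does so with the factor $w_p$. By Lemma 2.2, each further step of the scheme is $(1+CM\gamma)$-Lipschitz. Therefore

$$\|J_{o\to V}\|_{\rm op}\le\Lambda c_{pq},\qquad\|J_{o\to F}\|_{\rm op}\le\Lambda w_p.\tag{3.2}$$

By Lemma 2.2 and Gronwall's lemma, every such $V$ is also a $\Lambda$-Lipschitz function of $G$.

We call *ports* the operations $W^la^{l-1}$ and $(W^l)^*\delta^l$. A port inherits the indices $w$ and $c$ of its node. For ports $\alpha,\beta$, we use the following notation:

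- $g_\alpha$ is the vector that is multiplied at $\alpha$.
- $\partial_\alpha$ is the derivative with respect to an additive perturbation of the output of $\alpha$.
- The vector $\Gamma_\alpha$ and the matrices $J_{\beta\alpha}$, $H_{\alpha\beta}$ are defined by

$$\partial_\alpha F[e]=\langle\Gamma_\alpha,e\rangle,\qquad J_{\beta\alpha}=\partial_\beta g_\alpha,\qquad\partial_\alpha\partial_\beta F[e,e']=\langle e,H_{\alpha\beta}e'\rangle.$$

By (3.2), $\|\Gamma_\alpha\|\le\Lambda w_\alpha$ and $\|J_{\beta\alpha}\|_{\rm op}\le\Lambda c_{\beta\alpha}$.

**Lemma 3.2.** *Let $d_{\alpha\beta}=\sum_qw_qc_{\alpha q}c_{\beta q}$, so that $\sum_{\alpha,\beta}d_{\alpha\beta}\le C$. For $|G|,|G'|\le2R_0+2$,*

$$\|H_{\alpha\beta}\|_{\rm HS}\le\Lambda\sqrt N\,d_{\alpha\beta},\qquad\|J_{\beta\alpha}(G)-J_{\beta\alpha}(G')\|_{\rm HS}\le\Lambda\sqrt N\,c_{\beta\alpha}\,|G-G'|.$$

*Proof.* Let $I_o$ denote the inputs of $o$. For two variations $\partial,\partial'$, each at a port or in $G$, the second-order chain rule reads

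$$\partial\partial'V=\sum_oJ_{o\to V}\,D^2o\,[\partial I_o,\partial'I_o].\tag{3.3}$$

For $N\times N$ matrices we have $\|A\|_{\rm HS}\le\sqrt N\|A\|_{\rm op}$ and $\|\mathrm{diag}(g)\|_{\rm HS}=\sqrt N\|g\|$.

Take $V=F$, $\partial=\partial_\alpha$, $\partial'=\partial_\beta$, and let $o$ belong to node $q$. If $o$ is of kind I, it contributes a matrix of operator norm at most $\Lambda w_qc_{\alpha q}c_{\beta q}$. If $o$ is of kind II, it contributes at most four matrices $J^*\mathrm{diag}(\Gamma\psi)J'$. Here $\psi$ is a second partial derivative of $o$, and (3.2) gives

$$\|\Gamma\|\le\Lambda w_q,\qquad\|J\|_{\rm op}\le\Lambda c_{\alpha q},\qquad\|J'\|_{\rm op}\le\Lambda c_{\beta q}.$$

For both kinds, the Hilbert–Schmidt norm is at most $\Lambda\sqrt Nw_qc_{\alpha q}c_{\beta q}$. Summing over $o$ gives the first bound.

Now take $V=g_\alpha$, $\partial'=\partial_\beta$, and let $\partial$ be a variation of $G$ of norm one, so that $\partial I_o$ has norm at most $\Lambda$. An operation of kind I at node $q$ contributes a matrix of operator norm at most $\Lambda c_{\beta q}c_{q\alpha}$. An operation of kind II contributes matrices $J_{o\to g_\alpha}\mathrm{diag}(\psi\,\partial I_o)J'$. For both kinds, the Hilbert–Schmidt norm is at most $\Lambda\sqrt Nc_{\beta q}c_{q\alpha}$. Sum over $q$ using (3.1), and integrate along the segment from $G$ to $G'$. ∎

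Let $K,K'$ be perturbations of the matrix components of $G$. Let $K_\alpha$ be the matrix of $K$, or its transpose, that acts at port $\alpha$. Perturbing $G$ by $K$ amounts to adding $K_\alpha g_\alpha$ at each port, where $g_\alpha$ is itself perturbed. Hence

$$D^2F[K,K']=\sum_{\alpha,\beta}\Big(\langle K_\alpha g_\alpha,H_{\alpha\beta}K'_\beta g_\beta\rangle+\langle\Gamma_\alpha,K_\alpha J_{\beta\alpha}K'_\beta g_\beta\rangle+\langle\Gamma_\alpha,K'_\alpha J_{\beta\alpha}K_\beta g_\beta\rangle\Big).\tag{3.4}$$

### 3.2 Comparison of the widths $n$ and $2n$

Let $\chi(G)=1\wedge(R_0+1-|G|)_+$, and let $\mathsf m_N=\mathbf E[\chi(G)F(G)]$ at width $N$.

**Lemma 3.3.** *For all $n\ge1$, $|\mathsf m_{2n}-\mathsf m_n|\le\Lambda n^{-1/2}$.*

*Proof.* Let $N=2n$ and $S=\mathrm{diag}(I_n,-I_n)$. For $s\in[0,\pi/4]$, define $\mathcal T_sG$ by multiplying the diagonal $n\times n$ blocks of each matrix of $G$ by $\sqrt2\cos s$, and the off-diagonal blocks by $\sqrt2\sin s$. The $U$- and $v$-components are unchanged.

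Then $\mathcal T_{\pi/4}G=G$. Each new matrix is a linear combination of $G^l$ and $SG^lS$, which shows that $|\mathcal T_sG|\le2|G|$ and $|\dot{\mathcal T}_sG|\le2|G|$.

**Step 1. The two halves are nearly balanced.** Exchange the two halves of the neurons in all layers simultaneously. This isometry preserves the law of $G$ and commutes with $\mathcal T_s$.

Suppose that a function $Z$ on $\{|G|\le R_0+1\}$ is $\ell$-Lipschitz and changes sign under the exchange. Extend it to an $\ell$-Lipschitz function on the whole space and antisymmetrize the extension. The result has mean zero, so Lemma A.1 gives $\mathbf E[\chi|Z|]\le C\ell/\sqrt N$.

This applies to $\langle g,Sg'\rangle$ for any two fields $g,g'$ evaluated at $\mathcal T_sG$. By Lemma 3.2 and the inequality $N^{-1}|\mathrm{tr}(AS)|\le N^{-1/2}\|A\|_{\rm HS}$, it also applies to $N^{-1}\mathrm{tr}(J_{\beta\alpha}S)$. Thus, uniformly in $s$,

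$$\mathbf E\big[\chi\,|\langle g,Sg'\rangle|\big]\le\frac\Lambda{\sqrt N},\qquad\mathbf E\big[\chi\,|N^{-1}\mathrm{tr}(J_{\beta\alpha}S)|\big]\le\frac{\Lambda c_{\beta\alpha}}{\sqrt N}.\tag{3.5}$$

**Step 2. The derivative along the interpolation.** Let $K$ be an independent copy of $G$. Gaussian integration by parts gives

$$\frac{\mathrm d}{\mathrm ds}\mathbf E[\chi F(\mathcal T_sG)]=\mathbf E\big[\chi\,D^2F(\mathcal T_sG)[\dot{\mathcal T}_sK,\mathcal T_sK]\big]+\mathbf E\big[D\chi[K]\,DF(\mathcal T_sG)[\dot{\mathcal T}_sK]\big].$$

The last term is bounded by $\Lambda\,\mathbf P(|G|>R_0)\,\mathbf E|K|^2\le\Lambda e^{-N}$.

The map $\mathcal T_s$ multiplies the entry $(i,j)$ by a factor $\vartheta_{ij}$ with $\vartheta_{ij}^2=1+S_{ii}S_{jj}\cos2s$. Hence $\vartheta_{ij}\dot\vartheta_{ij}=-S_{ii}S_{jj}\sin2s$. Distinct entries of $K$ are independent, so the first term equals

$$-\sin(2s)\,\mathbf E\big[\chi\,D^2F(\mathcal T_sG)[K,SKS]\big],$$

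where only the matrix components of $K$ are retained.

Let $K_1,K_2$ be two matrices of $K$. Their corresponding entries have covariance $\varkappa/N$, with $|\varkappa|\le C$. For fixed vectors $g,g'$ and a fixed matrix $A$, direct computation gives

$$\begin{aligned}
\mathbf E\langle K_1g,\,A\,SK_2S\,g'\rangle&=\varkappa\,\langle g,Sg'\rangle\,N^{-1}\mathrm{tr}(AS),\\
\mathbf E\langle K_1g,\,A\,SK_2^*S\,g'\rangle&=\varkappa\,N^{-1}\langle Sg',ASg\rangle.
\end{aligned}$$

The same formulas hold when both $K_1$ and $K_2$ are transposed. Apply them to (3.4). Its last two terms have the same expectation, because $(K,SKS)$ is an exchangeable pair. Using Lemma 3.2, we obtain

$$\begin{aligned}
\big|\mathbf E_KD^2F[K,SKS]\big|\le{}&\Lambda\sum_{\alpha,\beta}d_{\alpha\beta}\Big(|\langle g_\alpha,Sg_\beta\rangle|+N^{-1/2}\Big)\\
&+\Lambda\sum_{\alpha,\beta}w_\alpha\Big(|N^{-1}\mathrm{tr}(J_{\beta\alpha}S)|+N^{-1}c_{\beta\alpha}\Big).
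\end{aligned}$$

Multiply by $\chi$, take expectations, and use (3.1) and (3.5). Integrating in $s$ gives

$$\big|\mathsf m_N-\mathbf E[\chi F(\mathcal T_0G)]\big|\le\Lambda N^{-1/2}.\tag{3.6}$$

**Step 3. The block diagonal endpoint.** The two halves $G^+,G^-$ of $\mathcal T_0G$ have the law of the environment at width $n$, and $|G^\pm|\le2|G|$. Restrict the fields computed from $\mathcal T_0G$ to the first half. They satisfy (2.12) in $G^+$, except that the scalar products are taken over all $N$ coordinates. The scalar product over the first half is $\langle g,g'\rangle+\langle g,Sg'\rangle$. Accordingly, set

$$\Delta_p=\sum_{q\prec p}w_q\sum_{g,g'}|\langle g,Sg'\rangle|,$$

where $g,g'$ range over the fields of the passes $p$ and $q$.

Define $u^+_k$ by accumulating the updates (1.3) at width $n$, built from the restricted fields. Then $\|u_k^+\|\le C$. At pass $p$, the restricted fields satisfy the forward and backward relations of the parameter $G^+_{k_p\gamma}+u^+_{k_p}$, up to additive errors of norm $C\Delta_p$. By the induction in Lemma 2.2, they are within $CM\Delta_p$ of the exact fields of that parameter.

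Thus $u^+$ satisfies the scheme in $G^+$ with a defect of at most $CM\sum_{p:\,k_p=k}w_p\Delta_p$ at step $k$. The same holds for the second half. Gronwall's lemma gives, on the support of $\chi$,

$$\Big|F(\mathcal T_0G)-\tfrac12\big(F(G^+)+F(G^-)\big)\Big|\le\Lambda\sum_pw_p\Delta_p.$$

By (3.5), the right-hand side multiplied by $\chi$ has expectation at most $\Lambda N^{-1/2}$.

Finally, $|F(G^\pm)|\le C$ wherever $\chi(G)$ or $\chi(G^\pm)$ is nonzero. Both cutoffs equal one outside an event of probability at most $2e^{-n}$. Hence $|\mathbf E[\chi(G)F(G^\pm)]-\mathsf m_n|\le Ce^{-n}$. With (3.6), this proves the lemma. ∎

### 3.3 End of the proof of Theorem 2

*Proof of Proposition 3.1.* By Proposition 1 and bounded convergence, $\mathsf m_N\to\bar F$. Summing Lemma 3.3 over the widths $2^jN$ gives $|\mathsf m_N-\bar F|\le\Lambda N^{-1/2}$.

Extend $F$ from $\{|G|\le R_0+1\}$ to a $\Lambda$-Lipschitz function bounded by $C$. The mean of the extension differs from $\mathsf m_N$ by at most $Ce^{-N}$. The result follows from the concentration inequality in Lemma A.1. ∎

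*Proof of Theorem 2.* Choose a scheme with $\gamma=1/N$ and $\mathsf W_1(\pi,\pi')\le1/N$. Choose a grid of mesh $1/N$ for $(\mathbf t,\mathbf x)$, with at most $CN^{m(d+1)}$ points. Proposition 3.1 and a union bound, combined with (2.1), (2.3) and (2.13), give

$$\mathbf E[\mathbf 1_{\mathcal A_N}\mathcal D_{N,M}]\le\Lambda\sqrt{\log(2N)/N}.$$

Insert this, (2.1), (2.5) and Corollary 2.5 into (2.16). For every $M\ge1$,

$$\mathbf E[1\wedge\mathcal E_{N,\eta}]\le e^{CM}\rho\sqrt{\log(1/\rho)}+Ce^{-cM^2}+e^{-N}.$$

Take $M$ to be a sufficiently large constant multiple of $\sqrt{\log(1/\rho)}$. ∎

## 4 Proof of Theorem 3

Let $\sigma=0$, so that $G^N_t=e^{-\lambda t}\theta_0$, and let $T\le1$. We prove (2.14) for small $T$. The method is a bound on response coefficients, in the spirit of [6].

**Step 1. The law of a scheme in $\bar G$.** Consider a scheme with one test pass. Replace the scalar products in (2.12) by their values in $\bar G$. This gives a program in the sense of Theorem B.1, and by Proposition 1 its limit law is that of the scheme in $\bar G$.

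Write $q\preceq p$ if $q\prec p$ or $q=p$. By Theorem B.1, the fields of layer $l$ can be realized as

$$h^l_p=\xi^l_p+\sum_{q\prec p}A^l_{pq}\delta^l_q,\qquad z^l_p=\zeta^l_p+\sum_{q\preceq p}B^l_{pq}a^l_q.\tag{4.1}$$

The variables $\xi^l_p,\zeta^l_p$ are centered Gaussian, with variances at most $C$ by Lemma 2.1. The coefficients are deterministic and satisfy

$$|A^l_{pq}|\le Cw_q+\mathbf E\Big|\frac{\partial a^{l-1}_p}{\partial\zeta^{l-1}_q}\Big|,\qquad|B^l_{pq}|\le Cw_q\mathbf 1_{q\prec p}+\mathbf E\Big|\frac{\partial\delta^{l+1}_p}{\partial\xi^{l+1}_q}\Big|.\tag{4.2}$$

The expectations are absent for $A^1$ and $B^L$. The ranges of the sums in (4.1) follow by induction. Indeed, $h^l_p$ depends only on the $\xi^l_q$ with $q\preceq p$ and the $\zeta^l_q$ with $q\prec p$, while $z^l_p$ depends in addition on $\zeta^l_p$.

**Step 2. Bounds on the coefficients.** Let $\alpha_l=K^l$ and $\beta_l=K^{L+1-l}$, where $K\ge1$ will be chosen. We claim that for small $T$,

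$$|A^l_{pq}|\le\alpha_lw_q,\qquad\sum_q|B^l_{pq}|\le\beta_l.\tag{4.3}$$

We use induction in the order of computation: by steps, and within a pass first upward in $l$ for $A^l$, then downward for $B^l$. For $A^1$ and $B^L$, the claim holds once $K\ge C$.

Drop the index $l$ from the fields. Wherever (4.3) is already known, $|z_q|\le|\zeta_q|+C\beta_l$. Any partial derivative $\partial$ in the Gaussian variables then satisfies

$$|\partial\delta_q|\le C\Big((|\zeta_q|+\beta_l)|\partial h_q|+|\partial\zeta_q|+\sum_{q'\preceq q}|B_{qq'}||\partial h_{q'}|\Big),\tag{4.4}$$

with $C$ independent of $M$ and $K$. Set

$$\mathcal G=\exp\Big(C\alpha_l\sum_qw_q(|\zeta_q|+\beta_l)\Big),$$

where the sum runs over the training passes. Insert (4.4) into the first relation of (4.1). Apply Gronwall's lemma to $\max_{p'\preceq p}\sum_q|\partial h_{p'}/\partial\xi_q|$, and to $\max_{p'\preceq p}|\partial h_{p'}/\partial\zeta_q|$ for fixed $q$. This gives

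$$\sum_q\Big|\frac{\partial h_p}{\partial\xi_q}\Big|\le\mathcal G,\qquad\Big|\frac{\partial h_p}{\partial\zeta_q}\Big|\le C\alpha_lw_q\,\mathcal G.$$

These two bounds use the rows of $A^l$ up to $p$, but only the rows of $B^l$ from earlier steps. Once row $p$ of $B^l$ is bounded, (4.4) also gives $\sum_q|\partial\delta_p/\partial\xi_q|\le C(|\zeta_p|+\beta_l)\mathcal G$. By (4.2),

$$|A^{l+1}_{pq}|\le C_1\alpha_lw_q\|\mathcal G\|,\qquad\sum_q|B^{l-1}_{pq}|\le C_1\beta_l\|\mathcal G\|,$$

where $C_1$ does not depend on $K$.

Fix $K\ge2C_1$, large enough for the initial cases. The training weights sum to at most $T$, so Jensen's inequality gives

$$\|\mathcal G\|^2\le\max_q\mathbf E\exp\big(2C\alpha_lT(|\zeta_q|+\beta_l)\big).$$

There is $T_0>0$, depending only on $L,d,\lambda,\phi$, such that this is at most $4$ in every layer when $T\le T_0$. The induction closes, and (4.3) follows.

**Step 3. Conclusion.** By (4.1) and (4.3), $|z^l_p|\le|\zeta^l_p|+C$, uniformly in $M$, $\gamma$ and $\pi'$. The scheme thus satisfies $\tau_M\le Ce^{-cM^2}$ at every time and input. Let $\gamma\to0$ and $\pi'\to\pi$, using Proposition 2.3. This proves (2.14) on $[0,T_0]$, and Section 2.4 applies.

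If the algorithm has a noise level $\sigma_N\to0$, its environment differs from $e^{-\lambda t}\theta_0$ by $\sigma_N$ times a process whose supremum norm is bounded in probability. This adds a vanishing term to $\omega$ in Proposition 2.3, so the limit is unchanged. ∎

## A Gaussian estimates

**Lemma A.1.** *The following bounds hold uniformly in $N$.*

1. *If $Z$ is a function of finitely many $G^N_{t_k}$, $t_k\le T$, and is $\ell$-Lipschitz for $\max_k|\cdot|_*$, then $\mathbf P(|Z-\mathbf EZ|>C\ell r/\sqrt N)\le2e^{-r^2}$.*
2. *For $s,t\le T$, $\mathbf P(|G^N_t-G^N_s|_*>C|t-s|^{1/2})\le e^{-N}$.*
3. *Estimate (2.1) holds, and there is $R_0$ such that $\mathbf P(\sup_{t\le T}|G^N_t|_*>R_0)\le e^{-N}$.*

*Proof.* In the coordinates $(U,\sqrt NW^l,v)$, the entries of $G^N$ are independent Gaussian processes with variances at most $C$. Thus $(G^N_{t_k})_k$ is a linear image of a standard Gaussian vector, under a map of norm at most $C/\sqrt N$ into $\max_k|\cdot|_*$. Item 1 is then the Gaussian concentration inequality.

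The increment $G^N_t-G^N_s$ has the law of $\varsigma\theta_0$ with $0\le\varsigma\le C|t-s|^{1/2}$. The standard bound on the norm of a Gaussian matrix gives $\mathbf E|\theta_0|_*\le C$. Concentration yields item 2, and it shows that $|G^N_t-G^N_s|_*$ has sub-Gaussian norm at most $C|t-s|^{1/2}$.

Dudley's chaining then gives (2.1) and $\mathbf E\sup_{t\le T}|G^N_t|_*\le C$. Applying item 1 to increasing finite sets of times gives the last claim. The three standard tools used here can be found in [16]. ∎

## B Construction of the limit environment

We use the following form of the master theorem [18, Section 2]; see also [19].

**Theorem B.1 (Yang).** *Take finitely many independent $N\times N$ matrices with i.i.d. $\mathcal N(0,1/N)$ entries. Independently, take finitely many initial vectors whose coordinates are i.i.d. copies of a fixed Gaussian vector. A program is a fixed finite list of vectors, each obtained from earlier ones by applying one of the matrices, its transpose, or a polynomially bounded function coordinatewise.*

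*For vectors $g^1,\dots,g^m$ of a program and any polynomially bounded $\psi$, almost surely,*

$$\frac1N\sum_i\psi(g^1_i,\dots,g^m_i)\longrightarrow\mathbf E\,\psi(\bar g^1,\dots,\bar g^m).$$

*The limit variables of the initial vectors have their coordinate law. Functions act on limit variables by composition. For each matrix $W$,*

$$\overline{Wg}=\xi_g+\sum_{g'}\bar g'\;\mathbf E\Big[\frac{\partial\bar g}{\partial\zeta_{g'}}\Big],\qquad\overline{W^*g'}=\zeta_{g'}+\sum_g\bar g\;\mathbf E\Big[\frac{\partial\bar g'}{\partial\xi_g}\Big].$$

*The sums run over the earlier products $W^*g'$ and $Wg$ respectively. The families $(\xi_g)$ and $(\zeta_{g'})$ are centered Gaussian, with covariances $\mathbf E[\bar g_1\bar g_2]$ and $\mathbf E[\bar g'_1\bar g'_2]$. They are independent of each other, of the families of the other matrices, and of the initial variables.*

The derivatives treat the Gaussian variables as distinct arguments. We use these formulas only for $\mathcal C^1$ functions with bounded derivatives.

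*Proof of Proposition 1.* **Step 1. The spaces and operators.** Fix a countable family $\mathscr F$ of functions. It consists of the rational linear forms and, for every $m$, a subset of $\mathcal C_c^\infty(\mathbf R^m)$ that is dense in $\mathcal C_0(\mathbf R^m)$. Let $\mathscr E_l$ be the countable set of formal expressions of layer $l$ generated by operations 1 and 2 at rational times, and by operation 3 with functions in $\mathscr F$. Write $e_N$ for the value of $e\in\mathscr E_l$ at width $N$.

At finitely many times, the matrices of $G^N$ are fixed linear combinations of independent Gaussian matrices. By Theorem B.1, every finite subfamily of $\mathscr E_l$ has a limit law in $\mathsf W_2$. These laws are consistent and define a probability measure on $\Omega_l=\mathbf R^{\mathscr E_l}$.

Let $\bar e$ be the coordinate indexed by $e$. For $\psi\in\mathscr F$, we have $\overline{\psi(e_1,\dots,e_m)}=\psi(\bar e_1,\dots,\bar e_m)$ almost surely. Since cylindrical functions are dense, the $\bar e$ form a dense rational subspace of $L^2(\Omega_l)$.

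For rational $t$, take for the $U$- and $v$-components of $\bar G_t$ the corresponding coordinates, and set $\bar G^l_t\bar e=\overline{G^l_te}$. Passing to the limit in Lemma A.1 gives, for rational $s,t\le T$,

$$\|\bar G^l_t\bar e\|\le R_0\|\bar e\|,\qquad\|(\bar G^l_t-\bar G^l_s)\bar e\|\le C|t-s|^{1/2}\|\bar e\|,$$

and the analogous bounds for the $U$- and $v$-components. Linear identities also pass to the limit. Thus $\bar G^l_t$ is well defined and extends to a bounded operator, and $\bar G$ extends to a locally $\frac12$-Hölder path on real times. Convergence of scalar products shows that $(\bar G^l_t)^*\bar e=\overline{(G^l_t)^*e}$.

**Step 2. Stability under the four operations.** For random vectors $g_N$ of layer $l$ and $g\in L^2(\Omega_l)$, write $g_N\rightsquigarrow g$ if

$$\|g_N-e_N\|\to\|g-\bar e\|\quad\text{in probability, for every }e\in\mathscr E_l.$$

By density and the triangle inequality, this is equivalent to the following condition: for every $\nu>0$, some $e$ satisfies $\|g-\bar e\|\le\nu$ and $\mathbf P(\|g_N-e_N\|>\nu)\to0$.

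The second formulation shows that the joint empirical law of finitely many such sequences converges in $\mathsf W_2$. Together with Lemma A.1, it also shows that $\rightsquigarrow$ holds for operation 1 and is preserved by operation 2, at all real times.

If $\psi$ is continuous with linear growth, then $\|\psi(g^1_N,\dots,g^m_N)-e_N\|^2$ is the empirical average of a continuous function of quadratic growth. It converges by the joint $\mathsf W_2$ convergence, so operation 3 preserves $\rightsquigarrow$. Scalar products converge for the same reason, so operation 4 preserves it too. Induction on the number of operations concludes the proof. ∎
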